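\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Irreducibility and gonality of periodic curves]{Irreducibility and gonality of periodic curves of bicritical rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the rational maps of degree $d$ with two critical points, one of which has period $n$, form an irreducible curve, for every $d$ and every $n$.

We also prove that the gonality of this curve is comparable to $d^n$, the largest possible order of growth. The same holds for the dynatomic curves of $z^d+c$.

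The proofs take place on the tree spanned by the Puiseux expansions of the punctures.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Three polynomials $z^2+c$ have a critical point of period $3$: the ``rabbit'', the ``corabbit'' and the ``airplane''. While both critical orbits are kept as they are, none of them can be deformed into another. One passes between them by twisting, in the manner worked out by L.~Bartholdi and V.~Nekrashevych~\cite{BN}. Suppose now that the critical point at infinity is set free. The three polynomials then become members of a single connected family of rational maps, namely $1+b/z-(1+b)/z^2$.

Does this happen in every period and in every degree? Let $\Per_n^d(0)$ be the curve of conjugacy classes of rational maps of degree $d$ with only two critical points, one of which has exact period $n$. The question whether it is connected goes back to J.~Milnor~\cite{M1,M2}; see~\cite{Ba} for this formulation. We shall prove (Theorems~\ref{th:higher} and~\ref{th:quadratic}):
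\begin{quote}
The curve $\Per_n^d(0)$ is irreducible over $\C$, and hence connected, for all $d\ge2$ and $n\ge1$.
\end{quote}

These curves are dynamical analogues of the modular curves. The invariant which governs their algebraic points is the \emph{gonality}, the least degree of a non-constant rational function. It is easily seen to be at most $d^n$. We show that this is its true order of growth (Theorem~\ref{th:gonality}):
\begin{quote}
For every $d\ge2$ there is $c_d>0$ such that the gonality of $\Per_n^d(0)$ is at least $c_d\,d^n$ for all $n$. All but finitely many algebraic points of $\Per^d_n(0)$ have degree at least $c_d\,d^n/2$ over $\Q$.
\end{quote}
This is the counterpart of D.~Abramovich's bound~\cite{Ab} for modular curves. The same statement holds for the dynatomic curves, which parametrise the points of period $n$ of the polynomials $z^d+c$ (Theorem~\ref{th:dynatomic}).

\subsection{Earlier work}
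Bartholdi~\cite{Ba} proved, for all $d$ and $n$, that the corresponding space of topological branched coverings is connected. For $d=2$, R.~Ramadas~\cite{Ra} deduced the irreducibility of $\Per_n^2(0)$ from the conjectural irreducibility over $\Q$ of the $n$th Gleason polynomial, which has been checked for $n\le19$. M.~Arfeux and J.~Kiwi~\cite{AK} solved the analogous problem for cubic polynomials, and X.~Buff, A.~Epstein and S.~Koch~\cite{BEK} treated prefixed critical points. J.~Doyle and B.~Poonen~\cite{DP} proved that the gonality of the dynatomic curves tends to infinity, with a lower bound linear in $n$.

Several of our tools have a history. The punctures of $\Per_n^2(0)$ and their rescaling limits were studied by J.~Stimson~\cite{St} and Kiwi~\cite{K1}, and Kiwi and M.~Rees~\cite{KR} computed intersection numbers there. For $d=2$, asymptotic transversality in the spirit of Proposition~\ref{pr:transversal} underlies Kiwi's computation of the Euler characteristic~\cite{K2}. Our arguments with quadratic differentials follow W.~Thurston~\cite{DH} and Epstein~\cite{Ep}, and reduction modulo a prime dividing $d$ is A.~Gleason's device. Proposition~\ref{pr:reider} is an elementary form of I.~Reider's method~\cite{Re}. We prove all the versions that we need.

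\subsection{Sketch of the method}
Up to a finite covering, $\Per_n^d(0)$ is a plane curve $\Phi_n(\tau,\delta)=0$ which is smooth away from the line $\delta=0$. Two components can therefore meet only on that line, and B\'ezout's theorem tells us how often they must do so. The same number can be read on the tree spanned by the roots $\tau$ of $\Phi_n$ in the field of Puiseux series in $\delta$.

A component defines an integer-valued function on this tree, and we compute its energy exactly. An integer-valued function of small mass cannot have that energy. For $d\ge3$ it follows that each component has more than half of the total degree. For $d=2$ we get only three eighths.

We then show that the punctures can be separated from each other while the self-intersection of the curve remains comparable to its degree. The estimate behind this finishes the case $d=2$. It also gives the bound on gonality, because a function of small degree again produces an integer-valued function on the tree with impossibly small energy.

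\subsection{Outline of the paper}
Section~\ref{se:curves} introduces the polynomials $\Phi_n$. Section~\ref{se:puiseux} describes the dynamics at their roots, and Section~\ref{se:tree} the tree which they span. We bound the degree of a component in Section~\ref{se:large}, separate the punctures in Section~\ref{se:separate}, and treat gonality in Section~\ref{se:gonality}.

\subsection{A remark on notation}
We write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$, and $f^k$ for the $k$th iterate of $f$. A prime on a dynamical system denotes the derivative in the dynamical variable; on a function of the parameters it denotes $\partial/\partial\tau$. Degrees, roots and resultants of polynomials in $\tau,\delta$ refer to $\tau$, and $\sum_A$ is a sum over the roots of $A$. The degree $d\ge2$ is fixed, and
\[\kappa=\frac{d-1}{d+1},\qquad N_k=\frac{d^{k-1}-1}{d-1},\qquad S_k=(d-1)\sum_{1\le j<k}N_j=N_k-(k-1).\]

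\section{The curves}\label{se:curves}
\subsection{A normal form}
For $\tau\in\C$ and $\delta\in\C^*$ let
\begin{equation}\label{eq:f}
f(z)=\tau+\frac{(1-\delta/z)^d-1}{d\delta},\qquad\text{so that}\quad f'(z)=\frac{(z-\delta)^{d-1}}{z^{d+1}}.
\end{equation}
The critical points are $0$ and $\delta$. Put $a_k=f^k(0)$; thus $a_1=\infty$ and $a_2=\tau$. We have $a_k=u_k/u_{k-1}^d$, where
\begin{equation}\label{eq:rec}
u_0=0,\qquad u_1=1,\qquad u_{k+1}=\tau u_k^d+\frac{(u_k-\delta u_{k-1}^d)^d-u_k^d}{d\delta}.
\end{equation}
The polynomial $u_k\in\Q[\tau,\delta]$ is monic of degree $N_k$. For $\delta\ne0$ it vanishes exactly when $a_k=0$.

The first return maps of~\eqref{eq:f} degenerate, as $\delta\to0$, to the maps
\[g_T(\zeta)=T+\frac{d\,\zeta^d}{\zeta^d-(\zeta-1)^d}.\]
The critical points of $g_T$ are $0$ and $1$. It has $d-1$ finite poles, which are simple and independent of $T$, and $g_T(\zeta)=\zeta+O(1)$ at infinity.

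\subsection{Transversality}
\begin{lemma}\label{le:thurston}
Let $g$ be a rational map of degree $d$, and $Q\ne0$ a meromorphic quadratic differential with $g_*Q=Q$. Suppose either that all poles of $Q$ are simple, or that its only multiple pole is a double pole at $\infty$ and $g(z)=z+O(1)$ there. Then $g^*Q=d\cdot Q$.
\end{lemma}
\begin{proof}
Let $\Delta=\{|z|<R\}$. The integral of $g_*|Q|-|g_*Q|\ge0$ over $\Delta$ equals $\int_{g^{-1}\Delta}|Q|-\int_\Delta|Q|$. In the first case this tends to $0$ as $R\to\infty$. In the second it is $O(1/R)$, since $g^{-1}\Delta\subset\{|z|<R+O(1)\}$. So $g_*|Q|=|g_*Q|$. The rational function $Q/g^*Q$ is then real, hence constant, and pushing forward shows that the constant is $1/d$.
\end{proof}

\begin{lemma}\label{le:smooth}
The gradient of $u_k$ does not vanish on $\{u_k=0,\ \delta\ne0\}$.
\end{lemma}
\begin{proof}
Let $p$ be the exact period of $0$. As $0$ is critical, $a_k$ and $a_p$ have the same gradient. For $2\le l\le p$ put $b_l=\prod_{j=l}^{p-1}f'(a_j)$. Then $\partial_\tau a_p=\sum b_l$ and $\partial_\delta a_p=\sum b_l\,\partial_\delta f(a_{l-1})$. Evaluate the identity $f-zf'=2f-\tau+\delta\,\partial_\delta f$ at $a_{l-1}$, multiply by $b_l$ and sum. The left-hand side telescopes to $a_p=0$, so
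\[2\sum b_la_l=\tau\,\partial_\tau a_p-\delta\,\partial_\delta a_p.\]

If the gradient vanishes, then $Q=\sum b_l\,dz^2/(z-a_l)$ has only simple poles, also at infinity. Since $b_{l+1}f'(a_l)=b_l$, the poles of $f_*Q-Q$ are simple and lie among $a_1,a_2,f(\delta)$. A non-zero quadratic differential has at least four poles, counted with multiplicity. So $f_*Q=Q$, and $f^*Q=d\cdot Q$. But $Q$ has a pole at $0$, and $f^*Q$ has none.
\end{proof}

\begin{lemma}\label{le:parabolic}
Let $\zeta_r=g_T^r(0)$, and suppose that $R\ge1$ is the first time at which $\zeta_R$ is $0$ or a pole of $g_T$. Then the orbit of $1$ is infinite, and $\sum_{r=0}^{R-1}1/(g_T^r)'(T)\ne0$.
\end{lemma}
\begin{proof}
By Fatou's theorem the parabolic point $\infty$ attracts an infinite critical orbit, which must be that of $1$. So $\zeta_1,\dots,\zeta_R$ are distinct from each other and from $1$. Put $b_r=1/(g_T^{r-1})'(T)$ and $Q=\sum_{r=1}^Rb_r\,d\zeta^2/(\zeta-\zeta_r)$.

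If $\sum b_r=0$, then $Q$ has at most a double pole at $\infty$. Its leading term cancels in $g_{T*}Q-Q$, because the multiplier at $\infty$ is $1$. The poles of $g_{T*}Q-Q$ are therefore simple, and lie among $\infty$ and the two critical values. As before $g_T^*Q=d\cdot Q$, whereas $g_T^*Q/Q\to1$ at infinity.
\end{proof}

\subsection{Resultants}
By Lemma~\ref{le:smooth} we have $u_k=\prod_{1<p\mid k}\Phi_p$, where $\Phi_p$ is monic and square-free and defines the locus of exact period $p$. Put $M_p=\deg\Phi_p$, so that $M_p=N_p-O(d^{p/2})$. A \emph{periodic factor} is a monic factor in $\Qb[\tau,\delta]$ of some $u_k$, $k\ge1$.

\begin{lemma}\label{le:resultant}
As $\delta\to\infty$, the roots of $u_k$ divided by $\delta^\kappa$ have distinct finite limits. If $A,B$ are coprime periodic factors, then $\Res(A,B)$ is a non-zero constant times $\delta^{\kappa\deg A\deg B}$.
\end{lemma}
\begin{proof}
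Give $\tau$ weight $1$ and $\delta$ weight $1/\kappa$. By~\eqref{eq:rec} the weighted degree of $u_k$ is $N_k$, and the leading forms satisfy $U_{k+1}=\tau U_k^d+\eta U_{k-1}^{d^2}$ with $\eta=(-1)^d\delta^{d-1}/d$. Set $\eta=1$ and reduce modulo a prime dividing $d$. Then $U_{k+1}$ is prime to $U_k$ by induction, and $U_{k+1}'=U_k^d$. So $U_{k+1}$ has simple roots, which is the first claim.

The product $AB$ divides some $u_k$. The resultant has no zero in $\C^*$ by Lemma~\ref{le:smooth}, and has the stated degree by the first claim.
\end{proof}

A bicritical map with critical points $c,c'$, for which $c,f(c),c'$ are distinct, can be brought to the form~\eqref{eq:f} with $c=0$ in exactly two ways. If $f(c)=c'$, it is conjugate to $\tau+z^{-d}$, and $c$ has period $n$ for only finitely many $\tau$. For $n\ge2$ the map $\{\Phi_n=0,\ \delta\ne0\}\to\Per_n^d(0)$ thus has dense image, and its fibres have at most four points. The curve $\Per_1^d(0)$ is the image of the family $z^d+c$. It is therefore enough to study $\Phi_n$, and we may do so over $\Qb$.

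\section{Dynamics over Puiseux series}\label{se:puiseux}
Fix a transcendental number $t$. Let $K\subset L$ be the fields of Puiseux series in $\delta$ over $\Qb$ and over $\overline{\Q(t)}$, with the valuation $v(\delta)=1$. In computations in $L$, the symbol $o(1)$ stands for an element of positive valuation, and a bar for the residue. A \emph{parameter} is an element $y\in L$ with $v(y)\ge0$. It defines a map $f$ by setting $\tau=y$, and we write
\[v_k=v(a_k),\qquad D_k=(v_k-1)^+.\]
The following rules are immediate from~\eqref{eq:f}:
\begin{equation}\label{eq:rules}
\begin{aligned}
f(z)&=\tau-z^{-1}(1+o(1))&&\text{if }v(z)<1,\\
v(f(z))&\ge-1&&\text{if }v(z)=1,\\
v(f(z))&=-1-d(v(z)-1)&&\text{if }v(z)>1.
\end{aligned}
\end{equation}
The inequality is strict exactly when $\overline{z/\delta}$ is a pole of $g_T$.

\subsection{The parabolic limit}
Call a parameter \emph{parabolic} if $v_k\ge1$ for some $k\ge2$. The roots of the $u_k$ are examples. Let then $q\ge2$ be least with $v_q>0$. The M\"obius map $J(z)=\bar\tau-1/z$ has $0$ as a point of period $q$, so it has order $q$. Hence $\bar\tau$ is real and algebraic, $J'>0$ at $\bar a_2,\dots,\bar a_{q-1}$, and $(J^{q-2})'(\bar\tau)=1$. In particular the residue of $a_q'$ is a positive real number.

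If $v(z)<0$, it follows that $f(z),\dots,f^{q-2}(z)$ are units and
\begin{equation}\label{eq:rotation}
f^{q-1}(z)=a_q-z^{-1}(1+o(1)).
\end{equation}
If $v_q$ were less than $1$, this would give $a_{rq}=ra_q(1+o(1))$ for all $r\ge1$, and no $v_k$ with $k\ge2$ would reach $1$. So $v_q\ge1$. Put $T=\overline{a_q/\delta}$. Then~\eqref{eq:rotation} gives
\begin{equation}\label{eq:return}
f^q(z)=z(1+o(1))\quad\text{if }0<v(z)<1,\qquad f^q(\delta\zeta)=\delta\,(g_T(\bar\zeta)+o(1)),
\end{equation}
the latter if $v(\zeta)\ge0$ and $\bar\zeta$ is not a pole of $g_T$.

Let $\chi(r)$ be $1$ if $r\equiv0$, $-1$ if $r\equiv1$ modulo $q$, and $0$ otherwise. The orbit is \emph{settled from time $k$} if there are $\alpha\in[0,1]$ and $i$ with $v_l=\alpha\chi(l-i)$ for all $l\ge k$. A time $k\ge2$ is \emph{wild} if $|v_k|\le1$ and the leading coefficient of $a_k$ is transcendental.

\begin{lemma}\label{le:settled}
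Consider a parabolic parameter. If $T$ is transcendental, then $v_k=\chi(k)$ for all $k\ge2$. If $k$ is wild, then the orbit is settled from time $k$.
\end{lemma}
\begin{proof}
For $r\ge1$ the point $g_T^r(0)$ is a rational function of $T$ over $\Q$, asymptotic to $rT$. If $T$ is transcendental it is never $0$ or a pole, and both claims follow. If $T$ is algebraic, then $J$ and $g_T$ map transcendental numbers to transcendental numbers. We conclude by iterating $J$ if $v_k=0$, and by~\eqref{eq:rotation} and~\eqref{eq:return} otherwise.
\end{proof}

\subsection{Close returns}
Until the critical orbit returns to $0$, put
\[\phi_k=\begin{cases}0&\text{if }v_k<1,\\ 2-2v_{k+1}^-&\text{if }v_k=1,\\ -(d-1)D_k&\text{if }v_k>1,\end{cases}\qquad\quad\lambda_k=\sum_{l=1}^{k-1}\phi_l.\]
Thus $\lambda_k\le2(k-1)$, and $\lambda_k$ can decrease only when $D_k>0$. By~\eqref{eq:rules}, for $k\ge2$,
\begin{equation}\label{eq:Lambda}
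\Lambda_k:=\lambda_k+2v_k^-=\sum_{l=2}^{k-1}\bigl(2v_l+(d-1)D_l\bigr).
\end{equation}
By~\eqref{eq:f} we have $v(f'(a_l))\ge-2v_l-(d-1)D_l$, with equality unless $a_l=\delta(1+o(1))$. Since $a_k'=\sum_{l=2}^k\prod_{j=l}^{k-1}f'(a_j)$, we get
\begin{equation}\label{eq:easy}
v(a_k')\ge-\Lambda_k\quad\text{provided that $\lambda_l\ge0$ for all $l\le k$.}
\end{equation}

For rational $\rho>0$, let the ball $B(z,\rho)$ be $\{z':v(z'-z)\ge\rho\}$ if $v(z)\ge0$, and $\{z':v(1/z'-1/z)\ge\rho\}$ if $v(z)\le0$.

\begin{lemma}\label{le:lipschitz}
If $\rho>1$ and $\rho\ge1+dD_k$, then $\rho+\phi_k>1$, and $f$ maps $B(a_k,\rho+\phi_k)$ into $B(a_{k+1},\rho)$.
\end{lemma}
\begin{proof}
If $v_k\le0$, use that $f$ is a polynomial in $1/z$ with integral coefficients. If $0<v_k\le1$, the difference quotients of $f$ on the ball have valuation at least $-2v_k$. So $v(f(z)-a_{k+1})\ge\rho-2v_{k+1}^-$, which suffices because $v_{k+1}^-\le1<\rho$. If $v_k>1$, then $\rho+\phi_k\ge1+D_k$, and $1/f(\delta\zeta)$ is $\delta\zeta^d$ times a power series with integral coefficients. So the difference quotients of $1/f$ on the ball have valuation at least $(d-1)D_k$.
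\end{proof}

A \emph{trap of period $p$} is a ball $B(\infty,\rho)$ with $\rho>1$ which $f^p$ maps into a strictly smaller ball $B(\infty,\rho')$. By the Schwarz lemma, $f^p$ strictly contracts it. A trap thus contains at most one periodic point, and that point is fixed by $f^p$.

\begin{lemma}\label{le:trap}
Let $0\le j<i$ and let $D>0$ be rational. Suppose that $a_1,\dots,a_{i-1}\ne0$, that $D_j,D_i\ge D$, that $D_l\le D$ for $j<l<i$, and that there is no trap of period less than $i-j$. Put $\rho_l=1+D+\lambda_i-\lambda_l$ and $B_l=B(a_l,\rho_l)$.

Then for $j<l<i$ we have $f(B_l)\subset B_{l+1}$ and $\rho_{l+1}\ge1+dD_l$, with strict inequality if $D_l<D$. If $\lambda_i-(d-1)D<\lambda_{j+1}$, then $B_{j+1}$ is a trap of period $i-j$ containing $B(\infty,1+dD)$.
\end{lemma}
\begin{proof}
The ball $B_i=B(0,1+D)$ maps into $B(\infty,1+dD)$. We argue by descending induction on $l$, knowing that $\rho_{l+1}>1$ and that $f^{i-l}$ maps $B_{l+1}$ into $B(\infty,1+dD)$. If $\rho_{l+1}\le1+dD_l$, then $B_{l+1}=B(\infty,\rho_{l+1})$. This is not a trap, so $\rho_{l+1}\ge1+dD$. The stated inequality follows, and Lemma~\ref{le:lipschitz} continues the induction. The last hypothesis says that $\rho_{j+1}<1+dD$, and then $B_{j+1}=B(\infty,\rho_{j+1})$ is a trap.
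\end{proof}

\begin{proposition}\label{pr:positive}
Suppose that the parameter is a root of $\Phi_n$, or satisfies $a_n=t\delta$. If $0<i<n$ and $D_i>0$, and $j\ge0$ is the last time before $i$ with $D_j\ge D_i$, then $\lambda_{i+1}\ge\lambda_{j+1}$. Consequently $\lambda_k\ge0$ for all $k\le n$.
\end{proposition}
\begin{proof}
In the first case there is no trap of period less than $n$, because $\infty$ has exact period $n$. In the second there is no trap at all, because the orbit settles. Apply Lemma~\ref{le:trap} with $D=D_i$.
\end{proof}

In particular, at a root of $\Phi_n$,
\begin{equation}\label{eq:early}
v_2\in\{0,1\}\quad\text{if }n\ge3,\qquad\quad v_3\le1\quad\text{if $n\ge4$ and $v_2=0$}.
\end{equation}

\begin{lemma}\label{le:distance}
If $x$ is a root of $\Phi_n$ and $y$ a root of $\Phi_p$, with $p<n$, then $v(x-y)\le1+2\Lambda_p(y)$.
\end{lemma}
\begin{proof}
Unless indicated otherwise, all quantities refer to $y$; note that $\Lambda_p=\lambda_p$. We first show that $\lambda_{l+1}+dD_l\le2\lambda_p$ for $0<l<p$. Let $D=\max_{0<l<p}D_l$. If $D=0$, then $\lambda_l$ is non-decreasing and there is nothing to prove. Otherwise Lemma~\ref{le:trap}, with $j=0$ and $i=p$, gives $\lambda_{l+1}+dD_l\le D+\lambda_p$. It also gives $(d-1)D\le\lambda_p$, because $B(\infty,1+dD)$ contains two periodic points and so lies in no trap.

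Suppose that $\beta=v(x-y)>1+2\lambda_p$, so that $\beta-\lambda_{l+1}>1+dD_l$. The two maps differ by a translation which preserves each ball $B(z,\beta)$. Lemma~\ref{le:lipschitz} then gives $a_l(x)\in B(a_l,\beta-\lambda_l)$ for $l\le p$, by induction. For $l<p$ we have $\beta-\lambda_l>1+D_l$, so $\phi_l(x)=\phi_l$. Hence $\lambda_p(x)=\lambda_p$, while $D_p(x)\ge\beta-\lambda_p-1>\lambda_p$. So $\lambda_{p+1}(x)<0$, contradicting Proposition~\ref{pr:positive}.
\end{proof}

\subsection{Transversality at the punctures}
\begin{proposition}\label{pr:transversal}
At every root of $\Phi_n$ we have $v(a_n')=-\Lambda_n$.
\end{proposition}
\begin{proof}
Since $a_n=0$, the $g_T$-orbit of $0$ reaches $0$ or a pole, for the first time at some $R$ with $qR\le n$. By Lemma~\ref{le:parabolic} the orbit of $1$ does neither, so no $a_l$ is of the form $\delta(1+o(1))$. Put $c_k=(f^{k-2})'(a_2)$. Then $v(1/c_k)=\Lambda_k\ge0$ and $a_n'=c_n\sum_{k=2}^n1/c_k$. We must show that the sum is a unit.

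For $k\le qR$, the terms with $k\equiv1\pmod q$ are $o(1)$. The others are given by $c_{rq+l}=(g_T^r)'(T)\,c_l+o(1)$, with $0\le r<R$ and $2\le l\le q$. So
\[\sum_{k=2}^{qR}\frac1{c_k}=a_q'\sum_{r=0}^{R-1}\frac1{(g_T^r)'(T)}+o(1),\]
and this is a unit by Lemma~\ref{le:parabolic}. We are done if $\lambda_k>0$ whenever $qR<k\le n$.

Suppose not. Since $\lambda_{qR}=0\le\lambda_{qR+1}$, the point $g_T^R(0)$ is a pole, and $\lambda_{qR+1}>0$. Let $i>qR$ be least with $\lambda_{i+1}=0$; then $i<n$, and $\sum_{k=2}^i1/c_k$ is a unit. Put $D=D_i>0$, so that $\lambda_i=(d-1)D$. The time $j$ of Proposition~\ref{pr:positive} has $\lambda_{j+1}=0$, and $D_l=0$ for $0<l\le qR$. So $j=0$, by the minimality of $i$.

Lemma~\ref{le:trap} now provides balls $B_1=B(\infty,1+dD),\dots,B_i=B(0,1+D)$, mapped cyclically into each other, and all its inequalities are strict. For $2\le l<i$ the ball $B_l$ therefore avoids $0$ and $\infty$, and $z$ and $z-\delta$ have constant leading terms on it. So $i$ divides $n$. Moreover, on these balls $f'=f'(a_l)(1+o(1))$. The same holds for the difference quotients of $f$, since the residue characteristic is zero.

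On $B_i$ we have $f^2(z)=\tau+\gamma z^d(1+o(1))$, where $v(\gamma)=1-d$. Hence $f^i(z)=a_i+c_i\gamma z^d(1+o(1))$. In the coordinate $\xi=(c_i\gamma)^{1/(d-1)}z$, the ball $B_i$ is the unit disc and $f^i$ reduces to a polynomial $\xi^d+C$. Let $\xi_r$ be the coordinate of $a_{ri}$. Then
\[c_{ri+k}=c_k\prod_{s=1}^r\bigl(d\,\xi_s^{d-1}\bigr)(1+o(1))\qquad(0\le r<n/i,\ 2\le k\le i).\]
As $v(c_{ri+2})\le0$, the $\xi_s$ with $0<s<n/i$ are units. The terms $1/c_{ri+1}$ are $o(1)$. So the residue of $\sum_{k=2}^n1/c_k$ is a non-zero multiple of $\sum_{0\le r<n/i}\prod_{s=1}^r(d\,\bar\xi_s^{\,d-1})^{-1}$. Up to a non-zero factor, this is the derivative in $C$ of the $(n/i)$th iterate of $0$ under $\xi^d+C$. Now $C$ is an algebraic integer, and that derivative is congruent to $1$ modulo $d$, so it is not zero.
\end{proof}

\section{The tree of discs}\label{se:tree}
\subsection{Integration on the tree}
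Let $\T$ be the set of discs $e=\{y\in L:v(y-x)\ge s\}$, where $x\in K$ is a parameter and $s>0$ is a real number, the \emph{depth} of $e$. For a function $F$ on $\T$ put
\[\int F=\int_0^\infty\sum_{e\text{ of depth }s}F(e)\,ds.\]
The \emph{length} of a set of discs is the integral of its indicator function. We write $\int_yF$ for the integral over the discs which contain $y$. For $A\in L[\tau]$ let $[A](e)$ be the number of roots of $A$ in $e$. Thus $\int[A]F=\sum_A\int_yF$.

If $s$ is rational, we call $y=x+t\delta^s$ a \emph{generic point} of $e$. For $A\in K[\tau]$, the number $v(A(y))$ is the Gauss valuation of $A$ on $e$. It is piecewise linear in $s$, with slope $[A]$. The leading coefficient of $A(y)$ is a polynomial $\widetilde A\in\Qb[t]$ of degree $[A](e)$. If also $B\in K[\tau]$, then no cancellation occurs in $A+tB$. Its Gauss valuation is the smaller of those of $A$ and $B$, and $[A+tB](e)$ is accordingly $[A](e)$ or $[B](e)$, or their maximum in case of a tie.

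We apply this to the monic polynomials of degree $N_k$
\[w_k=u_k-t\delta\,u_{k-1}^d,\qquad w_k^\circ=u_k-t\,u_{k-1}^d,\]
whose roots satisfy $a_k=t\delta$ and $a_k=t$ respectively. For every parameter $y$,
\[\int_y[u_k]=v(u_k),\qquad W_k:=\int_y[w_k]=v(u_k)-D_k,\qquad W_k^\circ:=\int_y[w_k^\circ]=v(u_k)-v_k^+.\]
At a root of $u_k$, the last two are $1+dv(u_{k-1})$ and $dv(u_{k-1})$. Formula~\eqref{eq:Lambda} becomes
\begin{equation}\label{eq:Lambdau}
\Lambda_k-2dv(u_{k-1})=\lambda_k-2W_k^\circ=-(d-1)\sum_{j=2}^{k-1}\bigl(v(u_j)+W_j\bigr).
\end{equation}

\subsection{Intersection numbers}
Put $\pair AB=\kappa\deg A\deg B-\int[A][B]$. Lemma~\ref{le:resultant} says that $\pair AB=0$ for coprime periodic factors. If the periodic factor $A$ is prime to $u_k$, it follows that
\begin{equation}\label{eq:means}
\pair{w_k}A=\sum_AD_k\ge0,\qquad\pair{w_k^\circ}A=\sum_Av_k^+\ge0,\qquad\sum_Av_k=\kappa\deg A,
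\end{equation}
the last provided that $A$ is also prime to $u_{k-1}$.

\begin{lemma}\label{le:numbers}
Let $j\ge2$ and $i\ge1$.
\begin{itemize}
\item[(i)] The numbers $\pair{w_i}{u_j}$ and $\pair{w_i^\circ}{u_j}$ depend only on $i$ modulo $j$. They vanish for $i=1$, and equal $-(1-\kappa)N_j$ and $\kappa N_j$ for $i=j$. Also $\pair{w_j}{w_j}=-(1-\kappa)N_j$.
\item[(ii)] We have $\pair{w_i}{u_j}\le\frac2{d(d+1)^2}N_j$ and $\pair{w_2}{u_j}\le0$.
\item[(iii)] If $d=2$, then $\pair{w_i^\circ}{u_j}\le\frac23N_j$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By the homogeneity of~\eqref{eq:rec}, $w_{j+i}\equiv u_{j+1}^{d^{i-1}}w_i$ modulo $u_j$, and likewise for $w^\circ$. The two sides have the same degree, and $\pair{u_{j+1}}{u_j}=0$. We have $w_1=w_1^\circ=1$. For $i=j$, sum $W_j$ and $W_j^\circ$ over the roots of $u_j$, and use $N_j=dN_{j-1}+1$. Finally, $W_j=v(u_j)$ at the roots of $w_j$, so $\pair{w_j}{w_j}=\pair{w_j}{u_j}$.

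(ii) We may assume $i\ge2$ and $j=i+r$ with $r\ge1$. At a root of $w_i$ we have $v_{i+l}=\chi(l)$ for $l\ge0$, by Lemma~\ref{le:settled}. So $v(u_{i+1})=d^2v(u_{i-1})+d-1$, and $\pair{w_i}{u_{i-1}}=0$ gives $\pair{w_i}{u_{i+1}}=0$. Next, $v(u_j)=d^{r-1}v(u_{i+1})+\nu$, where $\nu=\sum_{l=2}^rd^{r-l}\chi(l)\ge0$. Since $N_j=d^{r-1}N_{i+1}+N_r$,
\[\pair{w_i}{u_j}=\kappa N_iN_r-\sum_{w_i}\nu.\]
If $q=2$, then $\nu=(d^{r-1}+(-1)^r)/(d+1)\ge\kappa N_r$. In that case also $v_2=1$, for with $T=0$ no $v_k$ would equal $1$. The number of roots with $q=2$ is therefore $\sum_{w_i}v_2=\kappa N_i-\pair{w_i}{u_2}$. By~(i) it is at least $\kappa N_i$, and it equals $N_i$ if $i=2$. We conclude using $N_iN_r\le N_j/(d(d-1))$.

(iii) With $j=i+r$ as before, \eqref{eq:rec} gives $v(u_j)\ge2^{r+1}v(u_{i-1})$ at the roots of $w_i^\circ$. So $\pair{w_i^\circ}{u_j}\le\frac13N_i(N_j-2^{r+1}N_{i-1})=\frac13N_i(2^{r+1}-1)\le\frac23N_j$.
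\end{proof}

\subsection{The size of the tree}
\begin{lemma}\label{le:depth}
Every disc which contains a root of $w_j$ has depth at most $2j$, and
\[\int[w_j]\Bigl(1+(d-1)\sum_{i<j}[w_i]\Bigr)\le N_j\Bigl(\kappa S_j+2\kappa(j-2)+\frac{37}{36}\Bigr).\]
\end{lemma}
\begin{proof}
For a root $y$ of $w_j$, the integral $\int_y1$ is the order of the first transcendental coefficient of $y$, which is $v(\partial y/\partial t)$. Differentiating $a_j(y)=t\delta$, and using~\eqref{eq:easy} and Proposition~\ref{pr:positive}, we get $\int_y1\le1+\Lambda_j\le2j$. By~\eqref{eq:Lambdau} the integral in the statement is at most
\[\sum_{w_j}\Bigl(1+2dv(u_{j-1})-(d-1)\sum_{i=2}^{j-1}v(u_i)\Bigr)=N_j\bigl(1+2\kappa(N_j-1)-\kappa S_j\bigr)+(d-1)\sum_{i=2}^{j-1}\pair{w_j}{u_i}.\]
Here $N_j-1=S_j+j-2$. By Lemma~\ref{le:numbers}, the terms with $i\ge j-2$ in the last sum are not positive, and the others contribute at most $S_{j-2}/9\le N_j/36$.
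\end{proof}

\begin{lemma}\label{le:length}
The set of discs which contain a root of $w_2\cdots w_k$ has length at most $\frac{2d-1}{d-1}N_k$.
\end{lemma}
\begin{proof}
Put $X_j=[w_j]-[w_j^\circ]$ and $Y_j=[w_j^\circ]-d[w_{j-1}]$. By~\eqref{eq:rules}, $\int_yX_j$ and $\int_yY_j$ are the points nearest to $v_j$ in $[0,1]$ and in $[-1,0]$ respectively. Evaluating them at the roots of $w_j$, $w_j^\circ$ and $w_{j-1}$ gives $\int X_j^2=N_j$ and $\int Y_j^2=dN_{j-1}$.

Let $o_j\le N_j$ be the length of $\{X_j>0\}$. Almost everywhere on that set we have $0<v_j<1$ at the generic point, so $v_{j+1}=-v_j$ and $Y_{j+1}=-X_j$. Hence $\{Y_j>0\}$ has length at most $dN_{j-1}-o_{j-1}$. If $[w_{j-1}]=0<[w_j]$, then $X_j>0$ or $Y_j>0$. Summing over $j$, the length in question is at most $o_k+d\sum_{j<k}N_j\le N_k+\frac d{d-1}N_k$.
\end{proof}

\section{Components are large}\label{se:large}
\begin{proposition}\label{pr:energy}
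Let $A$ be a monic factor of $\Phi_n$ in $\Qb[\tau,\delta]$, of degree $m$, and let $\mu=[A]$. Then
\[\int\mu(1-\mu)=\kappa m(2n-3-m)+(d-1)\sum_{j=2}^{n-1}\pair{w_j}A.\]
\end{proposition}
\begin{proof}
We have $\int\mu(\mu-1)=\sum_Av(A')$. At a root of $A$ we have $A'\cdot(u_n/A)=a_n'u_{n-1}^d$. Proposition~\ref{pr:transversal} and Lemma~\ref{le:resultant} give
\[\sum_Av(A')=\kappa m(dN_{n-1}-N_n+m)-\sum_A\Lambda_n=\kappa m(m-1)-\sum_A\Lambda_n.\]
Now use~\eqref{eq:Lambda} and~\eqref{eq:means}.
\end{proof}

For example, take $d=2$ and $A=\Phi_4$. Its roots have residues $0,0,\pm1,\pm\sqrt2$, the first two differ in order $1$, and both sides equal $-2$.

\begin{proposition}\label{pr:large}
Let $m\ge1$ be the degree of a factor of $\Phi_n$. If $d\ge3$ and $n\ge3$, then $m>N_n/2$. If $d=2$ and $n\ge4$, then $m>3\cdot2^{n-4}$.
\end{proposition}
\begin{proof}
Suppose not. Since $\mu(1-\mu)\le0$, Proposition~\ref{pr:energy} shows that $m\ge2n-3$. So $P=2m-(2n-3)$ is positive. It is at most $S_n$ if $d\ge3$, and at most $S_{n-2}+2N_{n-2}$ if $d=2$. We may thus write
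\[P=\sum_{j=2}^k\theta_jN_j,\qquad\theta_j=d-1\text{ for }j<k,\qquad\theta_k=\theta\ge0.\]
Here $k\le n-1$ and $\theta\le d-1$ if $d\ge3$. If $d=2$, then $k\le n-2$ and $\theta\le1$, except that we allow $\theta\le2$ when $k=n-2$. Put $\pi=\sum\theta_j[w_j]$.

Note that for $d=2$ the point $a_{n-1}$ is a zero of $\tau z^2-z+\delta/2$. So
\begin{equation}\label{eq:last}
v_{n-1}\in\{1,-v_2\}\quad\text{at the roots of $\Phi_n$, if $d=2$}.
\end{equation}
In particular $D_{n-2}=0$ there, and $\pair{w_{n-2}}A=0$. In all cases, therefore, Proposition~\ref{pr:energy} and~\eqref{eq:means} give
\[\int\mu(1+\pi-\mu)\ge\kappa m(P+2n-3-m)=\frac\kappa4(P+2n-3)^2.\]

On the other hand, $4\mu(1+\pi-\mu)$ is at most $(1+\pi)^2$. It is at most $0$ where $\pi=0$, because $\mu$ is an integer. By Lemma~\ref{le:length},
\[\kappa(P+2n-3)^2\le\int(\pi^2+2\pi)+\frac{2d-1}{d-1}N_k,\]
and by Lemmas~\ref{le:numbers}(i) and~\ref{le:depth},
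\[\int(\pi^2+2\pi)\le\kappa P^2+\sum_j\theta_jN_j\Bigl((1-\kappa)\theta_j+4\kappa(j-2)+\frac{37}{18}\Bigr).\]
Together these give
\begin{equation}\label{eq:fekete}
\kappa(2n-3)^2+\sum_j\theta_jN_j\Bigl(4\kappa(n-j)-(1-\kappa)(\theta_j+2)-\frac1{18}\Bigr)\le\frac{2d-1}{d-1}N_k.
\end{equation}

Put $g=n-k$. We have $(1-\kappa)(d+1)=2$ and $(d-1)\sum_{j<k}(k-j)N_j=N_k+\frac{S_k}{d-1}-\binom k2$. So the terms with $j<k$ add up to
\[4\kappa N_k-2\kappa k(k-1)+\Bigl(\kappa(4g-2)-\frac1{18}\Bigr)S_k\ge\Bigl(\kappa(4g+2)-\frac1{18}\Bigr)N_k-\kappa(k-1)(2k+4g-2).\]
Since $(k-1)(2k+4g-2)\le(2n-3)^2$, inequality~\eqref{eq:fekete} implies
\[\kappa(4g+2)-\frac1{18}+\theta\Bigl(4\kappa g-(1-\kappa)(\theta+2)-\frac1{18}\Bigr)\le\frac{2d-1}{d-1}.\]
If $d\ge3$, then $g\ge1$ and $\theta\le d-1$. The left-hand side is at least $3-\frac16$, and the right-hand side is at most $\frac52$. If $d=2$, then $g\ge2$ and $\theta\le2$. The left-hand side is at least $\frac{10}3-\frac16$, and the right-hand side is $3$. Both cases are absurd.
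\end{proof}

Since $\Phi_2=\tau$ and $M_n\le N_n$, we have proved:
\begin{theorem}\label{th:higher}
If $d\ge3$, then all the polynomials $\Phi_n$ and all the curves $\Per_n^d(0)$ are irreducible over $\C$.
\end{theorem}

\section{Separating the punctures}\label{se:separate}
\subsection{A pencil}
Let $x$ be a root of some $u_n$, and let $y=x+t\delta^s$ be the generic point of a disc $e$ of depth $s\ge1$. Since $a_q'(x)$ is a unit, $y$ is parabolic with the same $q$ as $x$. Its number $T$ is that of $x$ if $s>1$, and is transcendental if $s=1$.

\begin{lemma}\label{le:tame}
Suppose that no time up to $k$ is wild for $y$. Then for $l\le k$ we have $[w_l](e)=[w_l^\circ](e)=0$, and $[u_l](e)=0$ unless $v_l>1$.
\end{lemma}
\begin{proof}
We show by induction that $\tilde u_l$ is constant if $v_l\le1$. If $v_{l-1}\le1$, then $\tilde u_{l-1}$ is constant and $v_l\ge-1$; as $l$ is not wild, $\tilde u_l$ is constant. If $v_{l-1}>1$, then $v_{l-2}\le1$, and $\tilde u_l$ is proportional to $\tilde u_{l-2}^{d^2}$ by~\eqref{eq:rec}. In $w_l$ and $w_l^\circ$ the term $u_l$ can dominate only if $v_l\le1$, and the other term only if $v_l\ge0$, in which case $v_{l-1}\le1$. So the dominant terms have no roots in $e$.
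\end{proof}

Fix $n\ge5$, and put
\begin{align*}
h&=\tau a_{n-2}a_{n-1}^2a_n/\delta,& n'&=n-2,&\sigma&=5\kappa-1=\tfrac23&&\text{if }d=2,\\
h&=a_{n-1}^2a_n/\delta,& n'&=n-1,&\sigma&=3\kappa-1\ge\tfrac12&&\text{if }d\ge3.
\end{align*}
Write $H=v(h)$ and $\ell=v(\delta h/a_n)$. Let $u^*$, of degree $N^*$, be the part of $u_n$ prime to $u_{n'}u_{n'-1}$. It is the product of the $\Phi_p$ with $p\mid n$ and $p\ge4$ if $d=2$, or $p\ge3$ if $d\ge3$. Then $h=u^*/(\delta E)$, where $E$ is a monic polynomial whose roots are roots of $u_{n'}u_{n'-1}$, and $1+\kappa\deg E=\kappa N^*-\sigma$.

\begin{lemma}\label{le:discs}
Let $x$ be a root of $u^*$, and let $y$ and $e$ be as above. If $H(y)>0$, then $s>1$ and $v_{n'}(y)\le1$. Moreover, $e$ contains no root of $u_{n'}u_{n'-1}$, and no root of $w_k$ or $w_k^\circ$ with $k\le n'$.
\end{lemma}
\begin{proof}
By~\eqref{eq:early}, $v_2(y)$ is $1$ if $q=2$, and $0$ otherwise. The sums $2\chi(r)+\chi(r+1)$ and $\chi(r-1)+2\chi(r)+\chi(r+1)$ are at most $1$, and the second vanishes if $q=2$. So $H\le0$ if the orbit is settled from time $n'$. By Lemma~\ref{le:settled}, $s>1$ and no time up to $n'$ is wild, so Lemma~\ref{le:tame} applies.

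If $v_{n'}>1$, then $v_{n'+1}=-1-dD_{n'}$ and $v_{n'+2}=v_2$, which gives $H<0$. It remains to treat $u_{n'-1}$ when $v_{n'-1}>1$. Then $z=a_{n'}$ has valuation less than $-1$. If $d\ge3$, then $v_n=v_2$ and $H<0$. If $d=2$, substituting $a_{n-1}=\tau-z^{-1}(1+o(1))$ gives
\[h=\frac\tau\delta\bigl(u_3z+1-2\tau^2+o(1)\bigr).\]
If $v_2=0$, then $v(u_3)\le1$ by~\eqref{eq:early}, and $H<0$. If $v_2=1$, then $H>0$ forces $u_3z=-1+o(1)$, that is, $\tilde u_3\tilde u_{n-2}=-\tilde u_{n-3}^2$. Here $\tilde u_{n-2}$ is constant. Also $\tilde u_3$ has degree at most $1$, because the roots of $u_3=\tau^3-\tau+\delta/2$ have distinct residues. So $\tilde u_{n-3}$ is constant.
\end{proof}

For each root $x$ of $u^*$, let $\beta_x\ge1$ be the largest $s$ with $H(x+t\delta^s)=0$. The open disc $\{v(y-x)>\beta_x\}$ contains no pole of $h$, so $H>0$ on all of it, and two such open discs are equal or disjoint. Let $\Omega$ be the set of members of $\T$ contained in one of them, and put $r=[u^*]$. Note that $r=[u_n]$ on $\Omega$. The integral of $r$ over the discs around $x$ outside $\Omega$ is $1+v(E(x))$. By Lemma~\ref{le:resultant}, every monic factor $A\in\Qb[\tau,\delta]$ of $u^*$ satisfies
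\begin{equation}\label{eq:gain}
\int_{\T\setminus\Omega}[A]\,r=(\kappa N^*-\sigma)\deg A.
\end{equation}

\subsection{Roots which share a disc}
The failure of the pencil to separate the roots is measured by
\[I=\int_\Omega[\Phi_n](r-1).\]
For a parameter $y$, put $I(y)=\int_y1_\Omega[\Phi_n]$.

\begin{lemma}\label{le:twins}
We have $I\le(d-1)\sum_{j=2}^{n'-2}\sum_{u_j}I(y)$.
\end{lemma}
\begin{proof}
Let $x$ be a root of $\Phi_n$. For rational $s>\beta_x$ and $y=x+t\delta^s$, put $G(s)=\Lambda_n(y)+v_n(y)-s$. Proposition~\ref{pr:transversal} shows that $G(s)=0$ for large $s$. We claim that $G(s)\ge0$ for all these $s$.

The function $a_{n-1}^2a_n=u_n/(u_{n-1}^{d-2}u_{n-2}^{2d})$ has a zero and no pole in the disc, so its leading coefficient at $y$ is not constant. Differentiating in $t$ gives $v(2a_{n-1}'/a_{n-1}+a_n'/a_n)=-s$. Also $v_{n-1}\le1$. For $d\ge3$ this is in Lemma~\ref{le:discs}, and for $d=2$ the function would otherwise be $\frac\delta2(1+o(1))$.

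For $k\le n'$ the functions $W_k$ and $W_k^\circ$ are constant on the disc, so~\eqref{eq:Lambdau} gives $\lambda_k(y)\ge\lambda_k(x)\ge0$. Since $D_{n'}$ and $D_{n-1}$ vanish at $y$, we have $\lambda_k(y)\ge0$ for all $k\le n$. By~\eqref{eq:easy},
\[s\le\max(\Lambda_{n-1}+v_{n-1},\ \Lambda_n+v_n).\]
The second entry exceeds the first by $v_{n-1}+v_n$. If $d\ge3$, this is $H+1-v_{n-1}>0$. If $d=2$, then $|v_{n-1}|\le1$, and by~\eqref{eq:rules} the difference is non-negative unless $v_{n-1}<0=v_2$. In that case $v_n=0$ and $H<0$, which is excluded. This proves the claim.

By~\eqref{eq:Lambdau},
\[G(s)=v(u_n)-s-(d-1)\sum_{j=2}^{n-2}\bigl(v(u_j)+W_j\bigr)+\bigl(v(u_{n-1})-(d-1)W_{n-1}\bigr).\]
The last bracket is constant: by Lemma~\ref{le:discs} if $d\ge3$, and because it equals $D_{n-1}=0$ if $d=2$. So the slope of $G$ is $r-1-(d-1)\sum_{j\le n'-2}[u_j]$, and its integral over $s>\beta_x$ is at most $0$. Sum over $x$.
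\end{proof}

\begin{proposition}\label{pr:loss}
For every $d$ we have $\limsup_{n\to\infty}I/M_n\le\frac{17}{72}$. If $d=2$, then for all $n\ge5$
\[I\le\frac{17}9(2^{n-4}-n+3)+\mathcal E_n,\qquad\mathcal E_n=\frac43\sum_{p\mid n,\ 4\le p<n}\Bigl(\frac np-1\Bigr)(p-3)M_p.\]
\end{proposition}
\begin{proof}
Let $y$ be a root of $\Phi_p$ with $p<n$. If $y$ is a pole of $h$, then $I(y)=0$. If $p\nmid n$, then $I(y)\le H(y)^+$. Suppose that $y$ is a root of $u^*$ and $I(y)>0$. Then its open disc contains a root of $\Phi_n$, so $\beta_y\le1+2\Lambda_p(y)$ by Lemma~\ref{le:distance}. Since $a_n'(y)=a_p'(y)$, Proposition~\ref{pr:transversal} gives
\begin{equation}\label{eq:divisor}
I(y)\le\int_y1_\Omega(r-1)=v(h'(y))+\beta_y\le\ell(y)+\Lambda_p(y).
\end{equation}

Let first $d\ge3$. Then $H^+\le2+D_n$ by~\eqref{eq:rules}. For $j\le n-3$ put $g=\gcd(j,n)\le n/2$. The roots of $u_g$ contribute $O(n)$ each, by~\eqref{eq:divisor}. The other roots of $u_j$ contribute in all at most $2N_j+\pair{w_n}{u_j/u_g}\le\frac{49}{24}N_j+N_g$, by Lemma~\ref{le:numbers}. So $I\le\frac{49}{24}S_{n-2}+O(n^2d^{n/2})$. This suffices, because $S_{n-2}\le N_n/9$ and $\frac{49}{216}<\frac{17}{72}$.

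Let now $d=2$, and put
\[\Psi=v_2+v(u_n)-W_{n-1}-W_{n-2}-W_{n-2}^\circ=v_2+v_{n-2}^++v_{n-1}+v_n+D_{n-2}+D_{n-1}.\]
Then $\Psi\ge H$, because $v_{n-1}-1\le D_{n-1}$. Also $\Psi\ge0$. Indeed, by~\eqref{eq:rules}, if $v_{n-1}\ge0$ then $v_{n-1}+v_n+D_{n-1}\ge0$; and if $v_{n-1}<0$ then $v_n\ge0$ and $v_{n-2}+v_{n-1}+D_{n-2}\ge0$. By continuity, $\Psi\ge H^+$ wherever $\tau u_n\ne0$. Put
\[b_p=M_p+\pair{w_{n-1}w_{n-2}w_{n-2}^\circ}{\Phi_p}.\]
Lemma~\ref{le:numbers} gives $\sum_{1<p\mid j}b_p\le(1+\frac19+\frac19+\frac23)N_j=\frac{17}9N_j$.

If $p\ge3$ and $p\nmid n$, then $\sum_{\Phi_p}I(y)\le\sum_{\Phi_p}\Psi=b_p$. If $p=2$, or if $p=3$ divides $n$, then the roots of $\Phi_p$ are poles of $h$, while $b_p\ge0$ by Lemma~\ref{le:numbers}(i) and~\eqref{eq:means}.

There remain the divisors $p\ge4$ of $n$. At a root of $\Phi_p$ we have $\ell\le v_2+v_{n-2}^++2v_{n-1}$. By~\eqref{eq:last} the right-hand side is non-negative, since $v_{n-1}=-1$ implies $v_2=v_{n-2}=1$. By~\eqref{eq:means} its sum over the roots is at most $b_p$. So~\eqref{eq:divisor} gives $\sum_{\Phi_p}I(y)\le b_p+\sum_{\Phi_p}\Lambda_p$.

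To bound the last sum, let $\bar D_j$ be the mean of $D_j$ over the roots of $\Phi_p$. Then $\bar D_2=\bar D_{p-1}=0$. Averaging the inequality $v_j\le1+D_j-2D_{j-1}$ gives $\bar D_{j-1}\le\frac13+\frac12\bar D_j$ for $3\le j<p$, so all these means are at most $\frac23$. By~\eqref{eq:Lambda}, $\sum_{\Phi_p}\Lambda_p\le\frac43(p-3)M_p$.

We insert these bounds in Lemma~\ref{le:twins}. We have $\sum_{j\le n-4}N_j=2^{n-4}-n+3$, and each divisor $p\ge4$ of $n$ has $n/p-1$ positive multiples up to $n-4$. This gives the stated inequality. Finally $\mathcal E_n\le\frac43n2^{n/2}$, which gives the bound on the limit.
\end{proof}

\subsection{The quadratic case}
\begin{theorem}\label{th:quadratic}
If $d=2$, then all the polynomials $\Phi_n$ and all the curves $\Per_n^2(0)$ are irreducible over $\C$.
\end{theorem}
\begin{proof}
The polynomials $\Phi_2=\tau$ and $\Phi_3=\tau^3-\tau+\delta/2$ are irreducible. So is $\Phi_4$, of degree $6$, by Proposition~\ref{pr:large}. Suppose that $n\ge5$ and that $\Phi_n=AA_1$ is a non-trivial factorisation. Put $A_0=u^*/\Phi_n$, order the factors so that $\int_\Omega[A][A_0]\le\int_\Omega[A_1][A_0]$, and let $B=A_1A_0$. Since $2[A][A_1]\le[\Phi_n]([\Phi_n]-1)$, we have $2\int_\Omega[A][B]\le I$.

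Write $\deg A=\varepsilon N^*$. Then $\frac38\le\varepsilon\le\frac58$ by Proposition~\ref{pr:large}. The inequality $((1-\varepsilon)[A]-\varepsilon[B])^2\ge0$ can be written
\[[A][B]\le(1-\varepsilon)^2[A]\,r+\varepsilon^2[B]\,r.\]
By~\eqref{eq:gain}, the integral of $[A][B]$ outside $\Omega$ is thus at most $\varepsilon(1-\varepsilon)N^*(\kappa N^*-\sigma)$. Its integral over $\T$ is $\kappa\varepsilon(1-\varepsilon)N^{*2}$, by Lemma~\ref{le:resultant}. Hence
\[I\ge2\sigma\varepsilon(1-\varepsilon)N^*\ge\tfrac5{16}N^*\ge\tfrac5{16}(2^{n-1}-5).\]
With Proposition~\ref{pr:loss}, this gives $\mathcal E_n>\frac{11}{18}2^{n-4}+n-3$.

That is false for $n\ge20$, because $\mathcal E_n\le\frac43n2^{n/2}$. For $n<20$ we use $M_4,\dots,M_9=6,15,27,63,120,252$. The non-zero values of $\mathcal E_n$ are
\[\begin{array}{c|ccccccc}
n&8&10&12&14&15&16&18\\ \hline
\mathcal E_n&8&40&124&336&80&824&2232\\
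\lfloor\frac{11}{18}2^{n-4}\rfloor+n-3&14&46&165&636&1263&2516&10027
\end{array}\]
so it is false there too.
\end{proof}

\section{Gonality}\label{se:gonality}
\subsection{Functions of small degree}
Call $F\in\Qb[\tau,\delta]$ \emph{admissible of exponent $\kappa_F$} if it is irreducible and monic of degree $N\ge2$, if the curve $F=0$ is smooth where $\delta\ne0$, and if the roots of $F$ divided by $\delta^{\kappa_F}$ have distinct finite limits as $\delta\to\infty$. Let $\mathcal H$ be the set of discs with $[F]\ge2$, and put
\[\Sigma(F)=\kappa_FN^2-\int_{\mathcal H}[F]^2.\]
One may think of $\Sigma(F)$ as the self-intersection of the curve once its branches have been separated.

\begin{proposition}\label{pr:reider}
Let $F$ be admissible, and let $\varphi$ be a non-constant rational function over $\Qb$ on the curve $F=0$. Then either $\deg\varphi\ge N$, or there are $\varepsilon\in[\frac1N,\frac12]$ and an integer-valued function $\mu$ on $\T$ such that
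\[2\varepsilon\deg\varphi\ge\varepsilon^2\Sigma(F)+\int_{\mathcal H}(\mu-\varepsilon[F])^2.\]
\end{proposition}
\begin{proof}
The function field has dimension $N$ over $\Qb(\delta)$. So $\varphi=A/B$ for coprime $A,B\in\Qb(\delta)[\tau]$ whose larger degree $m$ is at most $N/2$. If $m=0$, then $\deg\varphi\ge N$. Otherwise put $\varepsilon=m/N$, and let $R\ne0$ be the resultant of $A$ and $B$ as binary forms of degree $m$.

For each place $p$ of $\Qb(\delta)$, let $\gamma_p$ be the least valuation of a coefficient of $A$ or $B$. At $p=\infty$ we first substitute $\delta^{\kappa_F}\tau$ for $\tau$. The roots $x$ of $F$ are then integral at every place, so
\[z_p=\sum_F\bigl(\min(v_p(A(x)),v_p(B(x)))-\gamma_p\bigr)\ge0,\qquad\deg\varphi=-\sum_p(N\gamma_p+z_p).\]
We bound $v_p(R)$ from below at each place.

Let $p\ne0,\infty$, with local ring $\mathcal O$, and scale $A,B$ so that $\gamma_p=0$. Since the curve is smooth, $z_p$ is the length of $\mathcal O[\tau]/(F,A,B)$. This is at most the length of the scheme $A=B=0$ in $\mathbb P^1_{\mathcal O}$, which is $v_p(R)$. Undoing the scaling, $v_p(R)\ge2m\gamma_p+z_p$.

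Let $p=0$, and put $\mu=[A+tB]=[A-tB]$. Then $z_0=\int\mu[F]$. The resultant of $A+tB$ and $A-tB$ has the same valuation as $R$. Splitting both into primitive linear factors, we get $v_0(R)\ge2m\gamma_0+\int\mu^2$. Outside $\mathcal H$ we have $\mu[F]\le\mu^2$. So, with $z_0'=z_0-\int_{\mathcal H}\mu[F]\ge0$,
\[v_0(R)\ge2m\gamma_0+z_0'+\int_{\mathcal H}\mu^2.\]
The same argument applies at $p=\infty$, where the roots of $F$ have distinct residues. Taking the substitution into account, it gives $v_\infty(R)\ge2m\gamma_\infty+z_\infty+\kappa_Fm^2$.

Put $\Gamma=-\sum_p\gamma_p$ and $Z=z_0'+\sum_{p\ne0}z_p$. Since $\sum_pv_p(R)=0$, we have
\[2m\Gamma\ge\kappa_Fm^2+\int_{\mathcal H}\mu^2+Z,\qquad\deg\varphi=N\Gamma-\int_{\mathcal H}\mu[F]-Z.\]
Multiply the equality by $2\varepsilon$, insert the inequality, and discard the term $(1-2\varepsilon)Z\ge0$.
\end{proof}

\begin{corollary}\label{co:criterion}
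Suppose that there are $c>0$ and $j_0$ such that, for all large $n$, the polynomial $F_n$ is admissible and satisfies:
\begin{itemize}
\item[(a)] $c\,d^n\le\deg F_n\le d^n$ and $\Sigma(F_n)\ge c\,d^n$;
\item[(b)] for $j_0\le j\le n-3$, the set of discs with $\frac14d^{n-j}\le[F_n]\le2d^{n-j}$ has length at least $c\,d^j$.
\end{itemize}
Then there is $c'>0$ such that, for all large $n$, the curve $F_n=0$ has gonality at least $c'd^n$.
\end{corollary}
\begin{proof}
Gonality is the same over $\Qb$ and over $\C$. Given $\varphi$, we may assume that the second alternative of Proposition~\ref{pr:reider} holds. Let $j\ge j_0$ be least with $\varepsilon d^{n-j}\le\frac14$. If $j>n-3$, then $\varepsilon>1/(4d^3)$, and $\deg\varphi\ge\varepsilon\Sigma(F_n)/2$ suffices.

Otherwise the discs in~(b) lie in $\mathcal H$. On them $\varepsilon[F_n]\le\frac12$, so $|\mu-\varepsilon[F_n]|\ge\varepsilon[F_n]$. Hence $\deg\varphi\ge\frac c{32}\,\varepsilon d^{n-j}\cdot d^n$. Finally $\varepsilon d^{n-j}\ge\min(1/(4d),d^{-j_0})$, by the choice of $j$ and because $\varepsilon\ge d^{-n}$.
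\end{proof}

\subsection{The curves with a periodic critical point}
We use the theorem of G.~Frey~\cite{Fr}: if a geometrically irreducible curve over a number field has infinitely many points of degree at most $k$, then its gonality is at most $2k$.

\begin{theorem}\label{th:gonality}
For every $d\ge2$ there is $c_d>0$ such that, for all $n$, the gonality of $\Per_n^d(0)$ lies between $c_d\,d^n$ and $d^n$. This curve has only finitely many points of degree less than $c_d\,d^n/2$ over $\Q$.
\end{theorem}
\begin{proof}
The curve $\Phi_n=0$ covers $\Per_n^d(0)$ with degree at most $4$. So it suffices to bound its own gonality, and for the lower bound we may take $n$ large. The function $\delta$ has degree $M_n\le d^n$. The polynomial $\Phi_n$ is admissible of exponent $\kappa$, by Lemmas~\ref{le:smooth} and~\ref{le:resultant} and Theorems~\ref{th:higher} and~\ref{th:quadratic}. We check the conditions of Corollary~\ref{co:criterion}.

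(a) Put $r_0=r-[\Phi_n]$. By~\eqref{eq:gain} and Lemma~\ref{le:resultant},
\[\int_{\T\setminus\Omega}[\Phi_n]^2=\kappa M_n^2-\sigma M_n+\int_\Omega[\Phi_n]\,r_0.\]
Where $[\Phi_n]\ge2$ we have $[\Phi_n]^2\le2[\Phi_n]([\Phi_n]-1)$. So $\Sigma(\Phi_n)\ge\sigma M_n-2I$. Since $\sigma\ge\frac12$, Proposition~\ref{pr:loss} gives $\Sigma(\Phi_n)\ge M_n/40$ for large $n$.

(b) Let $\mathcal P_j$ be the set of discs of depth greater than $1$ with $[u_j]=1$ and $[w_j]>0$. We first show that, for $n\ge j$, almost every disc of depth greater than $1$ with $[u_j]>0$ and $[w_j]>0$ satisfies
\begin{equation}\label{eq:growth}
[w_j]=[u_j],\qquad\tfrac12d^{n-j}[u_j]\le[u_n]\le2d^{n-j}[u_j].
\end{equation}
These functions are piecewise constant, so it is enough to consider rational depths. By Lemma~\ref{le:tame} the generic point has a first wild time $k\le j$, and $[u_{k-1}]=0<[u_k]$. So $v_k$ has slope $[u_k]$ as a function of the depth, and $0<|v_k|<1$ except at finitely many depths. By Lemma~\ref{le:settled}, the later non-zero $v_l$ are alternately $-v_k$ and $v_k$. In particular $v_j<1$, and $[w_j]=[u_j]$. The slope of $v_l$ is $[u_l]-d[u_{l-1}]$. So for $l\ge k$ the ratio $[u_l]/(d^{l-k}[u_k])$ is an alternating sum $1-d^{-i_1}+d^{-i_2}-\cdots$ with $0<i_1<i_2<\cdots$, and lies in $[\frac12,1]$. This proves~\eqref{eq:growth}.

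Next we bound the length of $\mathcal P_n$. Let $x$ be a root of $\Phi_n$ and $y=x+t\delta^{\beta_x}$. The function $h/u_n$ has the same valuation at $x$ and $y$, and $H(y)=0$. Therefore
\[\int_x1_\Omega[w_n]=W_n(x)-W_n(y)\ge1+dv(u_{n-1}(x))-v(u_n(y))=\ell(x).\]
By~\eqref{eq:means}, $\sum_{\Phi_n}\ell$ is $4\kappa M_n$ if $d=2$ and $2\kappa M_n$ if $d\ge3$. So $\int_\Omega[\Phi_n][w_n]\ge M_n$. By~\eqref{eq:growth}, the discs with $r\ge2$ contribute at most $2I$ to this integral, and the others at most the length of $\mathcal P_n$. By Proposition~\ref{pr:loss}, there is $j_0$ such that $\mathcal P_j$ has length at least $M_j/2$ for all $j\ge j_0$.

Almost everywhere on $\mathcal P_j$ we have $\frac12d^{n-j}\le[u_n]\le2d^{n-j}$. The discs of $\mathcal P_j$ have depth at most $2n$, by Lemma~\ref{le:depth}. So those with $[u_n/\Phi_n]>\frac14d^{n-j}$ form a set of length at most $8n\,d^{j-n}(N_n-M_n)$. This is less than $M_j/4$ for large $n$, uniformly in $j$, and~(b) follows.

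The last statement follows from Frey's theorem.
\end{proof}

\subsection{Dynatomic curves}
Let $\Delta_n(z,c)$ be the $n$th dynatomic polynomial of $f_c(z)=z^d+c$, defined by $f_c^n(z)-z=\prod_{p\mid n}\Delta_p$. The affine curve $\Delta_n=0$ is smooth and irreducible. For $d=2$ this is due to A.~Douady and J.~Hubbard and to T.~Bousch respectively; see~\cite{GO} for all $d$.

\begin{theorem}\label{th:dynatomic}
The conclusions of Theorem~\ref{th:gonality} hold for the curves $\Delta_n=0$.
\end{theorem}
\begin{proof}
Let $N=d^n-O(d^{n/2})$ be the degree of $\Delta_n$ in $z$. It is the degree of the function $c$, which gives the upper bound. Put $F_n=\delta^N\Delta_n(\tau/\delta,\delta^{-d})$. As $\Delta_n(z,0)$ has simple roots, $F_n=0$ is a covering of degree $d$ of the dynatomic curve, totally ramified over $c=0$. So $F_n$ is admissible of exponent $1$.

Its roots are the points of exact period $n$ of $\tau\mapsto\delta^{1-d}(\tau^d+1)$. This map sends each of the $d$ discs of depth $d-1$ around the roots of $\tau^d+1$ onto the unit disc by a similarity. The roots of $F_n$ are thus coded by the sequences of exact period $n$ in $d$ letters. The discs of a given depth in $((j-1)(d-1),\,j(d-1)]$ which contain periodic points correspond to the words $\omega$ of length $j$, and $[F_n]$ is the number $r(\omega)$ of our sequences which begin with $\omega$.

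For $j\le n$ we have $r(\omega)\le d^{n-j}$ and $\sum_\omega r(\omega)=N$, which gives~(b). For a divisor $p$ of $n$, let $r_p(\omega)$ count in the same way the sequences of period dividing $p$. Then $\sum_\omega(r_p(\omega)-d^{p-j})^2$ vanishes if $j\le p$, and is at most $d^p$ otherwise. M\"obius inversion gives $\sum_\omega r(\omega)^2\le N^2d^{-j}+n^2d^{n/2}$ for $j<n$, while $r(\omega)\le1$ for $j\ge n$. Hence
\[\Sigma(F_n)\ge N^2-(d-1)\sum_{j=1}^{n-1}\bigl(N^2d^{-j}+n^2d^{n/2}\bigr)=N^2d^{1-n}-O(n^3d^{n/2}),\]
which gives~(a). We conclude by Corollary~\ref{co:criterion} and Frey's theorem.
\end{proof}

\end{document}
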